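\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sK}{\mathsf{K}}
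\newcommand{\sr}{\mathsf{r}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ann}{Ann}

\title[Mirror symmetry for non-abelian quotients]{Immersed Lagrangians and homological mirror symmetry for flag manifolds and non-abelian quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for the Fukaya categories of all monotone Grassmannians and partial flag manifolds of type A. More generally, we treat Fano quotients of a vector space by a compact group whose abelianization is smooth. One immersed Lagrangian, with finitely many brane structures, split-generates the Fukaya category. The category is equivalent to matrix factorizations of the Hori--Vafa effective superpotential.
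\end{abstract}

\maketitle

\section{Introduction}

A mirror built from Lagrangian tori is usually incomplete. For toric Calabi--Yau manifolds, Hong, Kim, Lau and Zheng \cite{HKLZ} describe the missing points by immersed Lagrangians. They obtain these from symplectic reduction and control them by comparison with tori in the Fukaya category. The same idea was applied to Grassmannians of planes in \cite{HKL}. The question behind both works is whether immersed Lagrangians supply \emph{all} the missing objects, so that homological mirror symmetry holds with the completed mirror.

The Grassmannian $\Gr(k,n)$ shows the difficulty. Its quantum cohomology is a sum of $\binom nk$ fields, and mirror symmetry predicts a Lagrangian brane for each of them. For $\Gr(2,4)$ the Gelfand--Cetlin torus accounts for four of the six. The other two are detected by a Lagrangian $U(2)$ \cite{NU,EL} or by an immersed Lagrangian \cite{HKL}. The broadest result known to us is the following.

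\begin{theorem}[Castronovo \cite{Cas}]
If $n$ is prime, the monotone Gelfand--Cetlin torus, with its local systems, split-generates the monotone Fukaya category of $\Gr(k,n)$, and homological mirror symmetry holds.
\end{theorem}

In this paper we answer the question for all Grassmannians, all flag manifolds of type A, and a large class of other Fano quotients. For $\Gr(k,n)$ the generator is explicit. Consider the $k\times n$ matrices with orthogonal rows and with all entries of modulus one, the \emph{partial Hadamard matrices}. Their row spaces form a subset of $\Gr(k,n)$, which is singular in general. A small perturbation of this construction is an immersed Lagrangian, and it carries a brane for each of the $\binom nk$ summands.

We now describe the general setting. Let a compact connected group $G$ act unitarily on $V=\C^N$. Fix a maximal torus $H$, acting diagonally with weights $\rho_1,\dots,\rho_N$. Let $\fW$ be the Weyl group, and put $\theta=\sum_i\rho_i$. This is a character of $G$. We normalize the moment maps by $\mu_H(z)=\sum_i|z_i|^2\rho_i$ and set
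\[
Y=\mu_G^{-1}(\theta)/G,\qquad X=\mu_H^{-1}(\theta)/H .
\]

\begin{assumption}\label{ass}
The set $\mu_H^{-1}(\theta)$ is compact and meets every coordinate hyperplane, and $H$ acts freely on it. The set $\mu_G^{-1}(\theta)$ is non-empty, $G$ acts freely on it, and $\dim Y>0$.
\end{assumption}

Then $X$ is a toric Fano manifold and $Y$ is a Fano manifold. We scale the symplectic form so that both reduced forms represent $c_1$.

The mirror of $Y$ was predicted by Hori and Vafa \cite[Appendix A]{HV}. Let $\Lambda$ be the Novikov field, with parameter $\bT$, and let $\fh$ be the cocharacter lattice of $H$ tensored with $\Lambda$. Consider the points $\sigma\in\fh$ at which no $\rho_i$ vanishes and
\begin{equation}\label{eq:vacua}
\prod_{i=1}^N\rho_i(\sigma)^{\rho_i(\beta)}=(-1)^{\sum_{\alpha>0}\alpha(\beta)}\,\bT^{\theta(\beta)}\qquad\text{for every cocharacter }\beta .
\end{equation}
Here $\alpha$ runs over the positive roots. For each solution $\sigma$, the series
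\begin{equation}\label{eq:F}
F_\sigma(s)=\sum_{i=1}^N\rho_i(s)\Bigl(1-\log\frac{\rho_i(s)}{\rho_i(\sigma)}\Bigr)-\theta(\sigma)
\end{equation}
is invariant under the stabilizer of $\sigma$ in $\fW$. We regard it as a function on the formal neighborhood of $[\sigma]$ in the smooth variety $\fh/\fW$. It is called the \emph{effective superpotential}.

We write $\cF(Y)$ for the split-closed derived Fukaya category of immersed branes, summed over all values of the disc potential. The main theorem is as follows.

\begin{theorem}[Theorems \ref{thm:gen} and \ref{thm:hms}]\label{thm:main}
Let $Y$ satisfy Assumption \ref{ass}.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item There is an immersed Lagrangian $K\subset Y$, with transverse double points, which split-generates $\cF(Y)$ when it is given finitely many brane structures. The category $\cF(Y)$ is smooth and proper, and $HH^*(\cF(Y))\cong QH(Y)$.
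\item There is an equivalence of $\Z/2$-graded $A_\infty$-categories
\[
\cF(Y)\simeq\bigoplus_{[\sigma]}\MF\bigl(F_\sigma+u_1^2+\dots+u_N^2\bigr),
\]
where $[\sigma]$ runs over the $\fW$-orbits of solutions of \eqref{eq:vacua}.
\end{enumerate}
\end{theorem}

The variables $u_i$ only fix a parity. A summand is zero if $F_\sigma$ is not critical at $[\sigma]$. We do not assume that $QH(Y)$ is semisimple. For flag manifolds, the theorem can be stated with the mirror of Rietsch \cite{Rie}.

\begin{corollary}\label{cor:flag}
Let $Y$ be any monotone partial flag manifold of type A, and let $(\check Y,\check W)$ be its Rietsch mirror over $\Lambda$. Then $\cF(Y)$ is equivalent to the split closure of $\bigoplus_{\lambda\in\Lambda}\MF(\check Y,\check W-\lambda)$.
\end{corollary}

The proof avoids counting the polygons bounded by $K$. We use the Lagrangian correspondence
\[
Z=\mu_G^{-1}(\theta)/H\subset X^-\times Y,
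\]
and $K$ is the image under $Z$ of a perturbed moment fiber of $X$. First, $Z$ is a $G/H$-bundle over $Y$ with only even cohomology. A Leray--Hirsch argument then shows that $Z\circ Z^t$ is a sum of copies of the diagonal of $Y$. This carries generation from $X$ to $Y$. Second, we compute the ring $HF(Z,Z)$ from its Weyl symmetry and find that it is locally a complete intersection. Third, we prove an algebraic criterion. It says that a functor out of a category of matrix factorizations, whose endomorphism ring is of this kind, generates another category of matrix factorizations.

Several ingredients come from earlier work. The manifold $Z$ underlies the integration formula of Martin \cite{Mar}. Smith \cite{SmiC} studied the Floer theory of such Lagrangian flag manifolds in products of Grassmannians. The use of a resolution of the diagonal is due to Abouzaid and Smith \cite{AS}. The presentation of $QH(Y)$ that we find is of the type familiar from \cite{HV,BCK}. Lemma \ref{lem:chart} is a variant of results of Dyckerhoff \cite{Dyc}, Cho--Hong--Lau \cite{CHL} and Smith \cite{SmiS}.

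Like \cite{HKLZ}, we work with Floer theory defined by Kuranishi structures. We take as input Fukaya's theory of immersed correspondences \cite{Fuk} and the generation theorem for toric manifolds \cite{AFOOO,EL}. Section \ref{sec:floer} states what is used. We do not treat non-monotone symplectic forms or flag manifolds of other Lie types. Nor do we decide whether embedded Lagrangians alone generate.

Throughout, $\Lambda$ is the field of series $\sum_i a_i\bT^{A_i}$ with $a_i\in\C$ and real exponents $A_i\to+\infty$. The subring $\Lambda_0$ is given by $A_i\ge0$, and its maximal ideal $\Lambda_+$ by $A_i>0$.

The paper is organized as follows. Section \ref{sec:review} reviews quotients, correspondences and matrix factorizations. In Section \ref{sec:gen} we construct the generators and compute $HF(Z,Z)$. In Section \ref{sec:mirror} we prove the mirror equivalence and give examples.

\section{A review on symplectic quotients and Lagrangian correspondences}\label{sec:review}

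\subsection{Abelianization}\label{sec:abel}

There are natural maps
\[
X\xleftarrow{\ \iota\ }Z=\mu_G^{-1}(\theta)/H\xrightarrow{\ \pi\ }Y .
\]
The map $\iota$ is an embedding and $\pi$ is a fiber bundle with fiber $G/H$. The forms $\iota^*\omega_X$ and $\pi^*\omega_Y$ agree, since both pull back to the standard form on $\mu_G^{-1}(\theta)$. If $m$ is the number of positive roots, then $\dim Z=\dim Y+2m=\dim X-2m$. Hence $Z$ is an embedded Lagrangian in $X^-\times Y$. The Fano manifold $Y$ is simply connected. So $Z$ is simply connected, and therefore monotone.

The normal bundle of $Z$ in $X$ is the restriction of the sum $\cV_X$ of the line bundles associated with the positive roots. In particular $w_2(TZ)=\iota^*w_2(TX\oplus\cV_X)$.

By Kirwan's theorem \cite{Kir}, $H^*(BG)\to H^*(Y)$ is surjective; cohomology has complex coefficients. Since $Z\to Y$ is pulled back from $BH\to BG$, we obtain the following facts.
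\begin{itemize}
\item $X$, $Y$ and $Z$ have only even cohomology.
\item $\iota^*:H^*(X)\to H^*(Z)$ is surjective.
\item $H^*(Z)$ is free over $H^*(Y)$, on any classes that restrict to a basis of $H^*(G/H)$.
\end{itemize}
The Weyl group acts on $X$ by symplectomorphisms which preserve $Z$ and commute with $\pi$. We have $H^*(Z)^\fW=H^*(Y)$, and $\fW$ acts on the orientation of $Z$ by the sign character.

Let $L=\{|z_1|=\dots=|z_N|=1\}/H$ be the monotone moment fiber of $X$, and let $W$ be its disc potential. By \cite{CO}, the Maslov index two discs bounded by $L$ are the $N$ basic discs, and they are regular. So $W$ is a sum of $N$ monomials. For a critical point $p$ of $W$, we write $L_p$ for $L$ with the corresponding flat line bundle.

We weight a curve class $\beta$ in $X$ by the sign $(-1)^{w_2(\cV_X)\cdot\beta}$. With this twist, Batyrev's presentation \cite{FOOO-T} reads
\begin{equation}\label{eq:bat}
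QH(X)\cong\cO\bigl(\text{the scheme defined by \eqref{eq:vacua}}\bigr).
\end{equation}
The $i$-th toric divisor corresponds to $\rho_i$, so $c_1(X)$ corresponds to $\theta$. The isomorphism is $\fW$-equivariant.

\subsection{Immersed Lagrangian Floer theory}\label{sec:floer}

Let $M$ be a closed symplectic manifold with an oriented real vector bundle $\cV_M$, called the background. The manifold $M^-$ has the opposite form and the background $\cV_M\oplus TM$. We give $X$ the background $\cV_X$ and $Y$ the trivial one. Then $Z$ is relatively spin.

A \emph{brane} is a closed immersed Lagrangian with clean self-intersections, together with a relative spin structure, a flat complex line bundle and a weak bounding cochain $b$ over $\Lambda_+$. Thus $\fm_0^b=\lambda\cdot1$ for some $\lambda\in\Lambda_+$. For cleanly intersecting branes with the same $\lambda$, the Floer complex consists of differential forms on the intersection, with coefficients in $\Lambda_0$ and in a rank one local system.

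We call the reduction modulo $\Lambda_+$ the \emph{leading term}. The leading term of the differential is the de Rham differential. The leading term of the action of a brane's own Floer complex is the wedge product. A filtered chain map whose leading term is a quasi-isomorphism is a quasi-isomorphism.

Extending coefficients to $\Lambda$, taking the split-closed triangulated envelope and summing over $\lambda$ gives $\cF(M)$. Hamiltonian isotopic branes are isomorphic in $\cF(M)$. As usual, the category is built from finite collections of branes. Each argument below involves finitely many at a time, and we put them in general position. We write $\langle\,\cdot\,\rangle$ for the split-generated subcategory.

An object $P$ of $\cF(M_1^-\times M_2)$ is a correspondence from $M_1$ to $M_2$, and $P^t$ is its transpose. Objects of $\cF(M)$ are correspondences from a point. We use the following statements.

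\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} \emph{Composition} \cite[\S\S5--11, 14, 15]{Fuk}. There are $A_\infty$-bifunctors $(P',P)\mapsto P'\circ P$, associative up to natural isomorphism and natural for symplectomorphisms. Suppose that the fiber product of two branes is transverse and has clean self-intersections. Then the composition is this fiber product, with the product line bundle and some weak bounding cochain. In this case the maps
\[
\hom(P_1,P_2)\to\hom(P'\circ P_1,P'\circ P_2)
\]
are defined over $\Lambda_0$. If $P'$ is embedded, and each intersection point of $P'\circ P_1$ and $P'\circ P_2$ involves only one point of $P'$, the leading term is pull-back of forms. The same holds for composition on the other side.

\item\label{F2} \emph{Adjunction} \cite[\S\S7--9]{Fuk}. Composition represents a tri-module of quilted surfaces which is cyclically symmetric in its three entries. This gives natural isomorphisms
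\[
\hom(P\circ P',Q)\simeq\hom(P,Q\circ P'^t),
\]
up to a fixed shift. For $E,P\in\cF(M)$ we have $E^t\circ P\simeq\hom(E,P)$.

\item\label{F3} \emph{K\"unneth theorem} \cite[\S16]{Fuk}, \cite{Amo}. The functor
\[
\cF(M)^{op}\otimes\cF(M')\to\cF(M^-\times M'),\qquad (E,P)\mapsto P\circ E^t,
\]
is fully faithful.

\item\label{F4} \emph{Degrees.} A class of Maslov index $\mu$ lowers the degree of an operation by $\mu$, by the dimension formula. So the Floer complex of an embedded monotone Lagrangian is graded, with $\deg\bT=2$, and $b=0$ is a weak bounding cochain. If a transverse composition of such branes is connected, embedded and monotone, then its bounding cochain has degree one and hence vanishes.

\item\label{F5} \emph{The diagonal} \cite[Theorem 1.9]{FOOO-anti}. There is a natural ring isomorphism $HF(\Delta_M,\Delta_M)\cong QH(M)$, with signs twisted by $w_2(\cV_M)$. Its leading term is the identity, and it is graded if $M$ is monotone.

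\item\label{F6} \emph{Toric generation} \cite[Theorem 1.20]{AFOOO}, see also \cite{EL}. In a toric Fano manifold, every embedded brane is split-generated by the monotone moment fiber, equipped with the flat line bundles at the critical points of its potential. A background class is the same as a bulk deformation by $\pi i$ times an integral lift of that class, so backgrounds are allowed.
\end{enumerate}

\begin{remark}
The statements in \cite{Fuk} are written for $\fm_0^b=0$ and trivial line bundles. The geometric input there consists of unital multi-modules over \emph{curved} categories, which are constructed with no unobstructedness hypothesis. Subtract a constant multiple of the unit from the curvature of each category, with constants that add up under composition. By unitality, the multi-module equations are preserved. The homological algebra of \cite{Fuk} then applies to weak bounding cochains; see also \cite{LLL}. A flat line bundle weights each component of a moduli space by its boundary holonomy, and these weights are multiplicative under gluing.
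\end{remark}

We record two formal consequences.

\begin{lemma}\label{lem:unit}
For $M=X$ or $Y$, the diagonal $\Delta_M$ is a unit for composition.
\end{lemma}

\begin{proof}
Let $U=\Delta_M\circ(-)$. By \ref{F1}, $U$ preserves the underlying Lagrangians, and its leading term on morphisms is the identity. So $U$ is fully faithful. The diagonal is simply connected, so \ref{F4} gives $\Delta_M\circ\Delta_M\cong\Delta_M$ for the appropriate orientation. Thus $U^2\cong U$. Full faithfulness gives $U\cong\mathrm{id}$. Composition on the other side is treated in the same way.
\end{proof}

\begin{lemma}[cf.\ \cite{AS}]\label{lem:diag}
Let $M=X$ or $Y$. Suppose that $\Delta_M$ is split-generated by finitely many objects $E_j'\circ E_j^t$, with $E_j,E'_j\in\cF(M)$. Then the $E_j'$ split-generate $\cF(M)$, and $\cF(M)$ is smooth and proper. For every $M'$, the functor
\[
\cF(M^-\times M')\to\mathrm{Fun}(\cF(M),\cF(M')),\qquad P\mapsto P\circ(-),
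\]
is fully faithful. In particular $QH(M)\cong HH^*(\cF(M))$.
\end{lemma}

\begin{proof}
The object $E_j'\circ E_j^t$ acts as the functor $\hom(E_j,-)\otimes E'_j$. These functors therefore split-generate the identity functor. This gives generation and smoothness. Properness holds because the branes are compact.

Every $P\cong P\circ\Delta_M$ is split-generated by the objects $(P\circ E_j')\circ E_j^t$. So the functor of \ref{F3} is a Morita equivalence. Its composite with $P\mapsto P\circ(-)$ is $(E,E')\mapsto\hom(E,-)\otimes E'$, which is fully faithful by the Yoneda lemma. The last assertion follows from \ref{F5}.
\end{proof}

\subsection{Matrix factorizations}

Let $f\in\Lambda[[x_1,\dots,x_d]]$ vanish at the origin. We write $\Jac(f)$ for its Jacobian algebra and $\MF(f)$ for its category of finite rank matrix factorizations. Suppose that $f$ has an isolated critical point. Then $\MF(f)$ is split-closed \cite{Dyc}, and every non-zero object split-generates it \cite{Tak}.

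\begin{lemma}\label{lem:scherk}
Let $f$ and $g$ have isolated critical points, in $d$ and $d'$ variables, with $d\equiv d'\bmod2$. Suppose that some algebra isomorphism $\Jac(f)\to\Jac(g)$ sends $[f]$ to $[g]$. Then $\MF(f)\simeq\MF(g)$.
\end{lemma}

\begin{proof}
Split off the non-degenerate quadratic parts. The remaining series have the same number of variables, namely the embedding dimension of the Jacobian algebra. Over $\C$, an isolated singularity is determined up to a change of coordinates by its Jacobian algebra together with the class of the function \cite{Sch}, \cite[Theorem I.2.28]{GLS}. This applies here by finite determinacy, since $\Lambda\cong\C$ as abstract fields. Kn\"orrer periodicity finishes the proof.
\end{proof}

\section{Immersed generators for non-abelian quotients}\label{sec:gen}

In this section we prove Theorem \ref{thm:main}(1). We then compute the Floer cohomology of $Z$, which is the input for Section \ref{sec:mirror}.

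\subsection{The Floer cohomology of the correspondence}

By \ref{F4}, $Z$ is a brane with $b=0$. Put $A=HF(Z,Z)$. Composition with $Z$ and \ref{F5} give graded ring homomorphisms
\[
\sr_X:QH(X)\to A,\qquad \sr_Y:QH(Y)\to A .
\]
By \ref{F1}, their leading terms are $\iota^*$ and $\pi^*$. All three rings are defined over $\C[\bT]$. We denote these lattices by $QH(X)_0$, $QH(Y)_0$ and $A_0$.

\begin{prop}\label{prop:A}
The ring $A_0$ is free over $\C[\bT]$, and $A_0/\bT A_0=H^*(Z)$. The map $\sr_X$ is surjective. In particular $A$ is even and commutative. The map $\sr_Y$ makes $A$ a free $QH(Y)$-module of rank $|\fW|$.
\end{prop}

\begin{proof}
Transfer the Floer differential to $H^*(Z)[\bT]$. It is odd and $H^*(Z)$ is even, so it vanishes. The other assertions hold modulo $\bT$ by Section \ref{sec:abel}. They follow by the graded Nakayama lemma and a comparison of ranks.
\end{proof}

\subsection{Resolution of the diagonal}

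The next proposition lifts the Leray--Hirsch theorem to the Fukaya category.

\begin{prop}\label{prop:LH}
Up to a shift, $Z\circ Z^t\cong\Delta_Y^{\oplus|\fW|}$ in $\cF(Y^-\times Y)$.
\end{prop}

\begin{proof}
Choose $a_1,\dots,a_{|\fW|}\in A_0$ whose leading terms restrict to a basis of $H^*(G/H)$. By \ref{F2}, each $a_j\in\Hom(\Delta_Y\circ Z,Z)$ corresponds to a morphism $\Delta_Y\to Z\circ Z^t$. We show that the sum of these morphisms induces a quasi-isomorphism on $\hom(P,-)$, for every brane $P$ in $Y^-\times Y$. By naturality of the adjunction, the induced map is the composite
\begin{equation}\label{eq:LH}
\hom(P,\Delta_Y)^{\oplus|\fW|}\longrightarrow\hom(P\circ Z,Z)^{\oplus|\fW|}\xrightarrow{\ (a_j)\ }\hom(P\circ Z,Z).
\end{equation}

We may assume that $P$ is transverse to $\Delta_Y$. The composition $P\circ Z$ is transverse because $\pi$ is a submersion. Its points are pairs $(z,q)$, with $z\in Z$ and $q$ a point of $P$ lying over some $(\pi(z),y)$. Such a pair maps to $(\iota(z),y)\in X\times Y$. Since $\iota$ is an embedding, this image lies on $Z$ exactly when $y=\pi(z)$. So $P\circ Z$ meets $Z$ cleanly, in one copy of $G/H$ for each point of $P\cap\Delta_Y$.

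By \ref{F1}, the leading term of \eqref{eq:LH} sends the $j$-th copy of an intersection point to the restriction of $a_j$ to the fiber over that point. This is a quasi-isomorphism by the choice of the $a_j$. Hence \eqref{eq:LH} is a quasi-isomorphism, and the Yoneda lemma applies.
\end{proof}

Choose a small generic Hamiltonian diffeomorphism $\phi$ of $X$. Then $\phi(L)$ is transverse to $Z$, so
\[
K:\ \phi(L)\cap Z\xrightarrow{\ \pi\ }Y
\]
is a Lagrangian immersion. A multiple point of $K$ comes from distinct points of $\phi(L)$, and these can be perturbed independently. So we may assume that $K$ has only transverse double points. For each critical point $p$ of $W$, \ref{F1} gives a brane
\[
K_p=Z\circ\phi(L_p)\cong Z\circ L_p
\]
supported on $K$. Some of these branes may be zero objects.

\begin{theorem}\label{thm:gen}
Lemma \ref{lem:diag} applies to both $X$ and $Y$. The $L_p$ split-generate $\cF(X)$, and the $K_p$ split-generate $\cF(Y)$. The category $\cF(Y)$ is smooth and proper, and $HH^*(\cF(Y))\cong QH(Y)$.
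\end{theorem}

\begin{proof}
The manifold $X^-\times X$ is toric Fano, with monotone fiber $L\times L$. By \ref{F4}, the branes on this fiber at the critical points are the objects $L_{p'}\circ L_p^t$. By \ref{F6} they split-generate $\Delta_X$. Therefore $Z\circ Z^t\cong Z\circ\Delta_X\circ Z^t$ is split-generated by the objects
\[
Z\circ L_{p'}\circ L_p^t\circ Z^t\cong K_{p'}\circ(L_p^t\circ Z^t).
\]
By Proposition \ref{prop:LH}, the same is true of $\Delta_Y$. Now apply Lemma \ref{lem:diag}.
\end{proof}

\subsection{Computation of the ring $A$}

For a solution $\sigma$ of \eqref{eq:vacua}, let $\cO_\sigma$ be the completed local ring of $\fh$ at $\sigma$. The stabilizer $\fW_\sigma$ is generated by the reflections in the roots which vanish at $\sigma$. So $\cO_\sigma^{\fW_\sigma}=\Lambda[[y_1,\dots,y_r]]$, where $r=\dim H$, and $\cO_\sigma$ is free over this subring. We regard $F_\sigma$ as a series in the $y_j$.

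\begin{prop}\label{prop:martin}
Under \eqref{eq:bat}, the factor of $A$ at $\sigma$ is
\[
A_\sigma=\cO_\sigma\big/\bigl(\partial F_\sigma/\partial y_1,\dots,\partial F_\sigma/\partial y_r\bigr).
\]
It is either zero or a complete intersection. The map $\sr_Y$ gives an isomorphism
\[
QH(Y)\cong A^\fW=\bigoplus_{[\sigma]}\Jac(F_\sigma).
\]
In each $A_\sigma$, the classes $\sr_X(c_1(X))$ and $\sr_Y(c_1(Y))$ are equal to $F_\sigma$ up to additive constants.
\end{prop}

\begin{proof}
The brane structure on $Z$ is unique up to shift. By naturality, $\fW$ acts on $A_0$ and lifts the action on $H^*(Z)$. The map $\sr_X$ is equivariant, and $\sr_Y$ takes values in the invariants. The map $\sr_Y$ is injective and $\dim A^\fW=\dim H^*(Z)^\fW=\dim QH(Y)$. So $QH(Y)\cong A^\fW$.

We next find the kernel of $\sr_X$. For degree reasons, integration over $Z$ lifts uniquely to a homogeneous $\C[\bT]$-linear map $\int_Z:A_0\to\C[\bT]$. By uniqueness, $\int_Z$ transforms under $\fW$ by the sign character. The pairing $\int_Zaa'$ is perfect, because it is perfect modulo $\bT$. In the same way, $QH(X)_0$ has an invariant trace $\int_X$ with a perfect pairing. Define $\delta\in QH(X)_0$ by
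\[
\int_X\delta\star a=\int_Z\sr_X(a)\qquad\text{for all }a .
\]
Then $\delta$ is non-zero, anti-invariant and of degree $2m$. Since $\sr_X$ is surjective and both pairings are perfect, $\ker\sr_X=\Ann(\delta)$.

The ring $QH(X)_0$ is a graded equivariant quotient of the polynomial ring in $\bT$ and the characters of $H$. An anti-invariant polynomial is divisible by $\prod_{\alpha>0}\alpha$, which already has degree $2m$. So $\delta$ is a non-zero multiple of this product, and
\begin{equation}\label{eq:ann}
A=QH(X)\Big/\Ann\Bigl(\prod_{\alpha>0}\alpha\Bigr).
\end{equation}

Now work near $\sigma$, with linear coordinates $s_1,\dots,s_r$ on $\fh$. Differentiating \eqref{eq:F} gives
\[
dF_\sigma=-\sum_i\log\frac{\rho_i(s)}{\rho_i(\sigma)}\,d\rho_i .
\]
Taking logarithms in \eqref{eq:vacua}, we see that the factor of $QH(X)$ at $\sigma$ is $\cO_\sigma/(g_1,\dots,g_r)$, where $g_i=\partial F_\sigma/\partial s_i$. The $g_i$ form a regular sequence, since the quotient has finite length. Put $f_j=\partial F_\sigma/\partial y_j$. Then
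\[
g_i=\sum_jC_{ij}f_j,\qquad C_{ij}=\partial y_j/\partial s_i .
\]
Up to a constant, $\det C$ is the product of the positive roots which vanish at $\sigma$. So it equals $\prod_{\alpha>0}\alpha$ up to a unit of $\cO_\sigma$.

If some $f_j$ is a unit, then $\det C\in(g)$ by Cramer's rule, and \eqref{eq:ann} gives $A_\sigma=0$. Otherwise the $f_j$ form a regular sequence, and Wiebe's lemma \cite[Corollary 2.3.10]{BH} gives $(g):\det C=(f)$. In both cases $A_\sigma=\cO_\sigma/(f)$. Taking invariants gives $A_\sigma^{\fW_\sigma}=\Jac(F_\sigma)$.

Finally, $F_\sigma-\sum_is_ig_i=\theta(s)-\theta(\sigma)$. So $\sr_X(c_1(X))$ equals $F_\sigma$ up to a constant. The degree two elements $\sr_X(c_1(X))$ and $\sr_Y(c_1(Y))$ have the same leading term. Hence they differ by a multiple of $\bT$.
\end{proof}

\section{The mirror equivalence}\label{sec:mirror}

It remains to determine the $A_\infty$-structure on the branes $K_p$. We deduce it from the ring $A$ by homological algebra.

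\subsection{Charts of a dg algebra}

Let $\sK$ be a unital $\Z/2$-graded dg algebra over $\Lambda$, with non-zero finite-dimensional cohomology. We use left modules and graded commutators. Write $x=(x_1,\dots,x_d)$, with $d\geq1$.

\begin{defn}
A \emph{curved element with potential} $f\in\Lambda[[x]]$ is an odd element $\gamma\in\sK[[x]]$, with no constant term, such that
\[
d\gamma+\gamma^2=f\cdot1 .
\]
Its linear coefficients $\gamma_1,\dots,\gamma_d$ are then closed. We call $\gamma$ a \emph{chart} if the products $\gamma_{i_1}\cdots\gamma_{i_k}$, for $i_1<\dots<i_k$, give a basis of $H(\sK)$.
\end{defn}

We use the sign conventions in which $f$ is the disc potential when $\sK$ is the Floer algebra of a torus. The opposite choice negates all potentials, which amounts to the automorphism $\bT^a\mapsto e^{\pi ia}\bT^a$ of $\Lambda$.

For a bimodule $P$, a curved element gives a complex $P_\gamma=(P[[x]],\,d+[\gamma,-])$. Evaluation of normalized Hochschild cochains on $\gamma$ gives a chain map
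\[
\kappa_\gamma:CC^*(\sK,P)\to P_\gamma,\qquad \varphi\mapsto\sum_{j\ge0}\varphi_j(\gamma,\dots,\gamma).
\]
It is natural in $P$, and it is multiplicative for $P=\sK$.

The differential of $\sK$ is itself a Hochschild cocycle. Let $\eu\in HH^*(\sK)$ be the class of $\frac12d$. Since $d\gamma+[\gamma,\gamma]=2f-d\gamma$ is exact in $\sK_\gamma$, we have
\begin{equation}\label{eq:euler}
\kappa_\gamma(\eu)=[f]\in H(\sK_\gamma)
\end{equation}
for every curved element $\gamma$.

\begin{lemma}\label{lem:chart}
Suppose that $\sK$ is smooth and that $\gamma$ is a chart with potential $f$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The map $\kappa_\gamma$ is a quasi-isomorphism for every $P$ with finite-dimensional cohomology.
\item The series $f$ has an isolated critical point, and $HH^*(\sK)\cong H(\sK_\gamma)=\Jac(f)$.
\item $\Perf(\sK)\simeq\MF(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
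(i) The quadratic part of the curvature equation shows that $[\gamma_i,\gamma_j]$ is a scalar in cohomology. So $S=H(\sK)$ is a Clifford algebra on the $\gamma_i$. It has odd derivations $\eta_j$ with $\eta_j(\gamma_i)=\delta_{ij}$, and these anticommute.

Take first $P=\End_\Lambda(\sK)$, so that $HH^*(\sK,P)$ is $S$ acting by right multiplication. Filter $P_\gamma$ by the order in $x$. The first page of the spectral sequence is $\End_\Lambda(S)[[x]]$. Its differential is $\sum_ix_i\xi_i$, where $\xi_i$ is the commutator with left multiplication by $\gamma_i$. Let $\eta_j$ act on $\End_\Lambda(S)$ by composition on the left. Then $[\xi_i,\eta_j]=\delta_{ij}$ and $[\xi_i,\xi_j]=0$, so
\[
\Bigl[\sum_ix_i\xi_i,\ \sum_j\eta_j\frac{\partial}{\partial x_j}\Bigr]=\sum_ix_i\frac{\partial}{\partial x_i}+\sum_i\eta_i\xi_i .
\]
The $\eta_i\xi_i$ are commuting idempotents. So the right side is invertible in positive order, and the second page is concentrated in order zero. There it is the commutant of left multiplication, which consists of the right multiplications. This proves (i) for this $P$.

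Since $\sK$ is smooth and proper, $\End_\Lambda(\sK)\simeq\sK\otimes\sK^\vee$ split-generates all bimodules with finite-dimensional cohomology. So (i) holds in general.

(ii) Differentiating the curvature equation shows that the differential of $\partial\gamma/\partial x_i$ in $\sK_\gamma$ is $\partial f/\partial x_i$. Ordered products of these elements define a chain map from the Koszul complex of $(\partial f/\partial x_i)_i$ to $\sK_\gamma$. It is a quasi-isomorphism modulo $(x)$, because $\gamma$ is a chart. Hence it is a quasi-isomorphism. By (i), its cohomology is $HH^*(\sK)$, which is finite-dimensional. So the critical point is isolated, and the cohomology is $\Jac(f)$.

(iii) Send a module $Q$ to $(Q[[x]],d+\gamma)$. The differential squares to $f$. By the perturbation lemma, the image of a perfect module is homotopy equivalent to a factorization of finite rank. On the endomorphisms of the free module, this functor is the map $\kappa_\gamma$ for $P=\End_\Lambda(\sK)$. So it is fully faithful. Its image is a non-zero split-closed triangulated subcategory of $\MF(f)$, and hence is all of $\MF(f)$.
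\end{proof}

The following criterion transports a chart along a functor.

\begin{prop}\label{prop:transport}
Let $\Phi:\sE\to\sK$ be a unital homomorphism of smooth dg algebras with non-zero finite-dimensional cohomology. Suppose that $\sE$ has a chart $b$ in $d$ variables, with potential $w$. Suppose also that
\[
\Jac(w)=HH^*(\sE)\longrightarrow HH^*(\sE,\sK)
\]
is surjective, and that the target ring is a complete intersection. Then $\sK$ has a chart in $d$ variables. If $f$ is its potential, then the map $\Jac(f)=HH^*(\sK)\to HH^*(\sE,\sK)$ sends $[f]$ to the image of $[w]$.
\end{prop}

\begin{proof}
Put $R=\Lambda[[x]]$ and $\beta=\Phi(b)$. Then $\sK_\beta$ is a dg $R$-algebra; we denote its differential by $D$. By Lemma \ref{lem:chart} for $\sE$, we have $H(\sK_\beta)=HH^*(\sE,\sK)$. By hypothesis, this is the even algebra $R/(h_1,\dots,h_d)$, for a regular sequence $h_i$ in the maximal ideal.

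Choose odd elements $\zeta_i\in\sK_\beta$ with $D\zeta_i=h_i$. Their ordered products define a chain map from the Koszul complex of $(h_i)$ to $\sK_\beta$. It is a quasi-isomorphism, since both sides have cohomology $R/(h)$, generated by $1$. The sequence $x$ is regular on both complexes. So the map remains a quasi-isomorphism after setting $x=0$, where the Koszul differential vanishes. Thus the ordered products of the elements $\zeta_i|_{x=0}$ give a basis of $H(\sK)$.

Introduce new variables $c_1,\dots,c_d$. We construct an odd element $\Gamma=\sum_ic_i\zeta_i+O(c^2)$ of $\sK_\beta[[c]]$ such that
\begin{equation}\label{eq:Gamma}
D\Gamma+\Gamma^2\in R[[c]]\cdot1 .
\end{equation}
This holds to first order in $c$. Suppose that it holds up to an error $o$ of order $j\geq2$. The identity
\[
D(D\Gamma+\Gamma^2)+[\Gamma,D\Gamma+\Gamma^2]=0
\]
shows that the order $j$ coefficients of $o$ are $D$-closed. Since $R\to H(\sK_\beta)$ is surjective, each of them has the form $g\cdot1+D\eta$ with $g\in R$ and $\eta$ odd. Subtracting the terms $\eta$ from $\Gamma$ gives \eqref{eq:Gamma} to the next order.

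Now set $x=0$. Then $D$ becomes $d$, and $\Gamma|_{x=0}$ is a chart of $\sK$ in the variables $c$. Let $f$ be its potential. By \eqref{eq:euler}, the class $\eu\in HH^*(\sK)$ corresponds to $[f]$. The map $HH^*(\sK)\to HH^*(\sE,\sK)=H(\sK_\beta)$ is $\kappa_\beta$, and $\beta$ has potential $w$. By \eqref{eq:euler} again, this map sends $\eu$ to $[w]$.
\end{proof}

\subsection{The toric factor}

Let $d=\dim_\C X=N-r$. For a critical point $p$ of $W$, let $\sE_p$ be a dg model of the Floer algebra of $L_p$. Distinct branes $L_p$ are orthogonal, because a non-trivial rank one local system on a torus is acyclic. So Theorem \ref{thm:gen} gives
\[
\cF(X)=\bigoplus_p\Perf(\sE_p),
\]
and each $\sE_p$ is smooth.

Let $e_1,\dots,e_d$ be a basis of $H^1(L)$. The cohomology of $\sE_p$ is a Clifford algebra on the $e_i$. The element $\sum_ix_ie_i$, which deforms the line bundle, has curvature $W(pe^x)$ \cite{Cho,FOOO-T}. In other words, it gives a chart $b$ of $\sE_p$ with potential
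\[
W_p(x)=W(pe^x)-W(p).
\]
By Lemmas \ref{lem:diag} and \ref{lem:chart}, $QH(X)\cong\bigoplus_p\Jac(W_p)$.

\begin{lemma}\label{lem:c1}
The image of $c_1(X)$ in $\Jac(W_p)$ is $[W_p]$, up to an additive constant.
\end{lemma}

\begin{proof}
The action of $HF(\Delta_X,\Delta_X)$ on the identity functor is defined by the quilted complex of $(L,\Delta_X,L)$, which consists of forms on $L$. Applying $\kappa_b$ twists both boundary conditions by the line bundle $pe^x$. The image of a class is the result of its action on the constant function $1$ in the twisted complex.

Represent $c_1(X)$ by a closed two-form $\eta$ which vanishes near $L$ and whose integral over each disc class is half the Maslov index. By \ref{F4}, only classes of Maslov index zero and two contribute. The constant class gives $\eta|_L=0$. Classes with trivial boundary in $L$ give a term independent of $x$. So does the correction of order $\bT$ which makes $\eta$ a Floer cocycle.

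It remains to consider the index two classes $\beta$ with non-trivial boundary. Unfolding the seam turns a quilted strip with one seam point into a disc on $L$, with two boundary points and an interior point on the geodesic between them. The input point carries no constraint and is determined by the other two points. So the moduli space is that of index two discs with one boundary point and one interior point. These are the basic discs. They are regular, and they have minimal area, so no bubbling occurs. Integrating $\eta$ over the interior point gives $\int_\beta\eta=1$. The total contribution is therefore $W(pe^x)$.
\end{proof}

\subsection{Proof of the equivalence}

The local factors of $QH(X)$ give decompositions
\[
\Delta_X=\bigoplus_p\Delta_p,\qquad Z=\bigoplus_pZ_p,\qquad A=\bigoplus_pA_p,
\]
where $Z_p=Z\circ\Delta_p$ and $A_p=\End(Z_p)$. The non-zero $A_p$ are the local factors of $A$, so they are the non-zero rings $A_\sigma$ of Proposition \ref{prop:martin}. In the same way, the primitive idempotents $e$ of $QH(Y)$ give
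\[
\Delta_Y=\bigoplus_e\Delta_e,\qquad \cF(Y)=\bigoplus_e\cF(Y)_e .
\]

\begin{lemma}\label{lem:block}
For each $e$ there is a point $p$ with $eA_p\ne0$. For any such $p$, the brane $K_p$ split-generates $\cF(Y)_e$, and the map $e\,QH(Y)\to A_p$ is injective.
\end{lemma}

\begin{proof}
The ring $A$ is free over $QH(Y)$, so $eA\ne0$ and such a $p$ exists. As $A_p$ is local, $e$ acts on it as the identity. Hence $K_p\in\cF(Y)_e$. Moreover $A_p$ is a non-zero projective module over the local ring $e\,QH(Y)$. So it is free, and the map is injective.

By Proposition \ref{prop:LH}, $Z_p\circ Z^t$ is a direct summand of $\Delta_Y^{\oplus|\fW|}$, up to shift. The objects $\Delta_{e'}$ are mutually orthogonal and have local endomorphism rings. By the Krull--Schmidt theorem, $Z_p\circ Z^t$ is a sum of such objects. By \ref{F2},
\[
\Hom(\Delta_e,Z_p\circ Z^t)=\Hom(\Delta_e\circ Z,Z_p)=eA_p\neq0 .
\]
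So $\Delta_e$ occurs in this sum. The functor defined by $Z_p\circ Z^t$ takes values in $Z\circ\langle L_p\rangle\subset\langle K_p\rangle$. The same is then true of the identity functor of $\cF(Y)_e$.
\end{proof}

We can now prove the second half of the main theorem.

\begin{theorem}\label{thm:hms}
Let $e$ be the idempotent of the non-zero factor $\Jac(F_\sigma)$ of $QH(Y)$. Then
\[
\cF(Y)_e\simeq\MF(F_\sigma+u_1^2+\dots+u_N^2).
\]
\end{theorem}

\begin{proof}
Choose $p$ as in Lemma \ref{lem:block}. Replacing $\sigma$ by a point of its orbit, we have $A_p=A_\sigma$. Let $\sK$ be a dg model of the Floer algebra of $K_p$. Then $\cF(Y)_e\simeq\Perf(\sK)$. By Theorem \ref{thm:gen}, $\sK$ is smooth and $HH^*(\sK)=e\,QH(Y)$.

Taking $\sE_p$ cofibrant, we represent the functor $Z_p\circ(-)$ by a unital dg homomorphism $\Phi:\sE_p\to\sK$. The ring of natural transformations of this functor is $HH^*(\sE_p,\sK)$. By Lemma \ref{lem:diag}, it equals $A_p$. By associativity of composition, the maps
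\[
HH^*(\sE_p)\longrightarrow HH^*(\sE_p,\sK)\longleftarrow HH^*(\sK)
\]
are $\sr_X$ and $\sr_Y$. The first is surjective by Proposition \ref{prop:A}, and $A_p$ is a complete intersection by Proposition \ref{prop:martin}.

Proposition \ref{prop:transport} now gives a chart of $\sK$ in $d$ variables, with some potential $f$. By Lemma \ref{lem:chart},
\[
\cF(Y)_e\simeq\MF(f),\qquad \Jac(f)\cong e\,QH(Y)\cong\Jac(F_\sigma).
\]
The image of $[f]$ in $A_p$ is that of $[W_p]$. By Lemma \ref{lem:c1} and Proposition \ref{prop:martin}, it equals $[F_\sigma]$ up to a constant. Both classes lie in the maximal ideal, so the constant is zero. Since $e\,QH(Y)\to A_p$ is injective, the isomorphism $\Jac(f)\cong\Jac(F_\sigma)$ sends $[f]$ to $[F_\sigma]$.

Adding the squares $u_i^2$ changes neither the Jacobian algebra nor the class of the function. The numbers of variables are $N-r$ and $N+r$, which have the same parity. So Lemma \ref{lem:scherk} applies.
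\end{proof}

The proof also shows that closed-string mirror symmetry for $Y$ implies homological mirror symmetry, with any Landau--Ginzburg model.

\begin{corollary}\label{cor:any}
Let $\check W$ be a function on a smooth affine $\Lambda$-variety $\check Y$, with $\dim\check Y\equiv\dim_\C Y\bmod2$. Suppose that there is an algebra isomorphism $\Jac(\check W)\cong QH(Y)$ which sends $[\check W]$ to $c_1(Y)$. Then $\cF(Y)$ is equivalent to the split closure of $\bigoplus_\lambda\MF(\check Y,\check W-\lambda)$.
\end{corollary}

\begin{proof}
The critical points of $\check W$ are isolated. So the split closure is the sum of the categories of matrix factorizations of the formal germs of $\check W$ at these points, with critical values subtracted \cite{Dyc,Orl}. By Proposition \ref{prop:martin}, each germ has the same Jacobian algebra as some $F_\sigma$, with matching classes of the functions. This is a bijection between critical points and idempotents $e$. Also $\dim_\C Y=N-\dim G\equiv N+r\bmod2$. Apply Lemma \ref{lem:scherk} and Theorem \ref{thm:hms}.
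\end{proof}

\subsection{Examples}

\subsubsection{Flag manifolds}
Let $0=k_0<k_1<\dots<k_{\ell+1}=n$. Take
\[
G=\prod_{i=1}^\ell U(k_i),\qquad V=\bigoplus_{i=1}^\ell\Hom(\C^{k_i},\C^{k_{i+1}}).
\]
With $B_0=0$, the level set $\mu_G^{-1}(\theta)$ consists of the tuples $(B_1,\dots,B_\ell)$ with
\[
B_i^*B_i-B_{i-1}B_{i-1}^*=(k_{i+1}-k_{i-1})\cdot\mathrm{id}.
\]
Each $B_i$ is injective. So $G$ acts freely, and $Y$ is the manifold of flags with dimensions $k_1,\dots,k_\ell$.

The diagonal entries of the same equations define $\mu_H^{-1}(\theta)$. They force every column of every $B_i$ to be non-zero. So $H$ acts freely, and $X$ is a tower of projective bundles with the columns as homogeneous coordinates. Assumption \ref{ass} holds.

\begin{proof}[Proof of Corollary \ref{cor:flag}]
The Rietsch mirror is a smooth affine variety of dimension $\dim_\C Y$. Its Jacobian algebra is isomorphic to $QH(Y)$ \cite{Rie}, by an isomorphism which sends $[\check W]$ to $c_1(Y)$ \cite{LRYZ}. Apply Corollary \ref{cor:any}.
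\end{proof}

\subsubsection{Grassmannians}
For $Y=\Gr(k,n)$ we have $X=(\bP^{n-1})^k$, and $Z$ is the manifold of $k$ mutually orthogonal lines. The torus $L$ is a product of Clifford tori. So $\pi(L\cap Z)$ is the partial Hadamard locus of the introduction. Equation \eqref{eq:vacua} reads
\[
\sigma_a^n=(-1)^{k-1}\bT^n,\qquad a=1,\dots,k .
\]
If the $\sigma_a$ are distinct, $F_\sigma$ has a non-degenerate critical point. If some of them coincide, $F_\sigma$ has a non-zero term which is linear in the second power sum of their displacements, so it is not critical. Thus $\cF(\Gr(k,n))$ has exactly $\binom nk$ blocks. Each is the category of matrix factorizations of a non-degenerate quadratic form in $k(n-k)$ variables, and each is generated by a brane on $K$.

For $\Gr(2,4)$, the two blocks with $\sigma_2=-\sigma_1$ are those that the Gelfand--Cetlin torus misses.

Since $\phi$ can be taken arbitrarily small, we obtain a geometric consequence. Every brane in $\Gr(k,n)$ with non-zero Floer cohomology contains the row space of a partial Hadamard matrix. Otherwise it would be disjoint from $K$, and hence orthogonal to all the generators.

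\subsubsection{Quiver moduli}
The theorem applies to the Fano quiver moduli of \cite{FRS} whenever Assumption \ref{ass} holds. Examples are the quotients of $(\bP^{k-1})^n$ by $PGL_k$, for coprime $k$ and $n$ with $2\le k\le n-2$.

The case $k=2$, $n=5$ is the del Pezzo surface of degree five, and it gives a check of the signs in \eqref{eq:vacua}. The weights are $t_i-s_a$, with $1\le i\le5$ and $a=1,2$. At $\bT=1$, the equations are
\[
(t_i-s_1)(t_i-s_2)=1,\qquad \prod_i(t_i-s_a)=-1 .
\]
Each $t_i-s_1$ equals $v$ or $-1/v$, for a single number $v$. The solutions with $s_1\ne s_2$ are of two kinds. Either all five equal $v$, with $v^5=-1$ and $v\ne-1$, or exactly four equal $v$, with $v^3=1$ and $v\neq1$. These form seven Weyl orbits, which is the rank of $H^*(Y)$. On them $\theta$ takes the values $\frac12(5\pm5\sqrt5)$ once each and $-3$ five times. These are the known eigenvalues of quantum multiplication by $c_1$ on this surface.

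\end{document}
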